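\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\s}{{\mathbb S}}

\begin{document}
\title[Non-Sasakian K-contact rational homology spheres]{Non-Sasakian K-contact rational homology $5$-spheres via contact gluing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct infinitely many simply connected rational homology $5$-spheres which admit a K-contact structure but no Sasakian structure. This answers the question of Boyer and Galicki on K-contact versus Sasakian $5$-manifolds in the case $b_2=0$. We also find a K-contact form on $\s^5$ whose Reeb flow is not conjugate to that of any Sasakian structure. The examples are Seifert bundles over a symplectic $4$-orbifold with $b_2=1$, obtained by contact gluing along an $\s^1$-invariant contact structure. The canonical class of this orbifold is represented by a symplectic torus, which is impossible for a K\"ahler orbifold with $b_2=1$. The torsion in the homology of the $5$-manifold is arranged so as to record this fact.
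\end{abstract}
\tableofcontents

\section{Introduction and the main results}

A contact form $\eta$ on a closed manifold $M$ is called {\bf K-contact} if its Reeb flow preserves a compatible Riemannian metric. This is the case, for instance, when the Reeb flow is a circle action. If the metric can be chosen so that its cone is K\"ahler, the structure is called {\bf Sasakian}. The two notions are related in the same way as symplectic and K\"ahler structures, and a basic problem is to tell them apart by the topology of $M$.

The problem is especially delicate for simply connected $5$-manifolds, where formality, the hard Lefschetz property and the fundamental group give no information. Boyer and Galicki asked whether such a manifold can be K-contact without being Sasakian \cite[Open Problem 10.2.1]{BG}. After partial results in \cite{MRT, CMRV}, Mu\~noz \cite{Mu} showed that it can. His examples have $b_2=2$, and his obstruction comes from three disjoint curves spanning the homology of the quotient $4$-orbifold. It has no counterpart for rational homology spheres, since the quotient then has $b_2=1$ and any two curves meet. Sasakian structures on rational homology $5$-spheres have been studied closely, notably by Koll\'ar \cite{K1,K2}; see also \cite[Chapter 10]{BG} and \cite{MuT}. To our knowledge, it has remained open whether every simply connected K-contact rational homology $5$-sphere is Sasakian.

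What is needed is a symplectic $4$-orbifold with very small topology which behaves unlike any algebraic surface. In \cite{Ch}, building on work of Gay \cite{Ga}, Chen developed a procedure for making small symplectic $4$-manifolds by {\bf contact gluing}. One takes a concave piece and a convex piece whose boundaries are Seifert manifolds, presented by open books with periodic monodromy. The two contact structures are then $\s^1$-invariant, so they can be matched by comparing their dividing sets. When the convex piece is a homology ball, the canonical class of the result is read off from the concave piece. Our construction is also a contact gluing, with an orbifold disk bundle as the concave piece, and we then lift it to dimension $5$. We use two results of \cite{Ch} to identify the contact structure on the boundary of the convex piece.

Recall that a simply connected rational homology $5$-sphere whose second homology has odd order is spin, and is determined by that group \cite{Sm}. For $m\geq 0$, set
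$$
g_m:=39m^2+3m+1.
$$

\begin{theorem}\label{main}
Let $r\geq 180$, and let $p_0,p_1,\dots,p_r$ be distinct primes greater than $r$. The simply connected closed $5$-manifold $M$ with
$$
H_2(M,\Z)=\bigoplus_{m=0}^r\,(\Z/p_m)^{2g_m}
$$
admits a K-contact structure, and admits no Sasakian structure.
\end{theorem}

The sphere itself is of course Sasakian, but the same construction distinguishes the two geometries at the level of Reeb flows.

\begin{theorem}\label{sphere}
There is a K-contact form on $\s^5$ whose Reeb flow is a circle action that is not smoothly conjugate to the Reeb flow of any Sasakian structure. In particular, no Sasakian structure has this contact form.
\end{theorem}

Here is the mechanism. Let $\Sigma=\Sigma(2,3,13)$, with its canonical (Milnor fillable) contact structure $\xi_{can}$. The surface
$$
\bar X=\{z_1^2+z_2^3+z_3^{13}=0\}\subset \P(39,26,6,1)
$$
has $b_2=1$. It has three cyclic quotient singularities and one further singular point $o$, whose link is $\Sigma$. The complement of a neighborhood of $o$ is an orbifold disk bundle, and this is our cap. It contains the genus one curve $\{z_3=w^6\}$, where $w$ is the coordinate of weight $1$. Topologically, this curve is a page of a periodic open book of $\Sigma$ closed up by a disk, and it represents the canonical class. Gluing the cap to a contractible filling gives a symplectic orbifold with $b_2=1$ in which the same curve represents the canonical class. A K\"ahler orbifold with such a curve would have a holomorphic $2$-form, hence $b_2\geq 3$.

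In Theorem \ref{main} we must exclude all Sasakian structures, whose Reeb flows may have nothing to do with ours. The summands of $H_2(M,\Z)$ with $m\geq 1$ serve to determine the numerical type of any Sasakian quotient. The summand with $m=0$ then forces a canonical curve in it.

The convex piece is supplied by the following auxiliary statement.

\begin{proposition}\label{filling}
$(\Sigma,\xi_{can})$ has a contractible strong symplectic filling.
\end{proposition}

The Brieskorn sphere $\Sigma$ is one of the exceptions to the obstructions in \cite{ACM}. The Akbulut--Kirby contractible manifold which it bounds cannot be used, see \cite{MT,Ca}. We prove Proposition \ref{filling} in Sections 2 and 3. Section 4 constructs the K-contact manifolds, and Section 5 contains the obstruction and the proofs of the two theorems.

\begin{remark}
Several ideas come from earlier work. Using the genera of many isotropy curves, together with a bound on the number of singular points, to obstruct Sasakian structures is due to Koll\'ar \cite{K1,K2}, and it is central in \cite{Mu}. Our filling starts from the Liouville domain of Mitsumatsu \cite{Mi} and Geiges \cite{Ge}, and from its Lagrangian cylinders over closed orbits (cf.\ \cite{CLMM}). We attach a handle of Avdek \cite{Av} and then perform a Luttinger surgery, in the spirit of reverse engineering \cite{FPS}. Smoothly, the surgery is closely related to the twists along the boundary of a figure-eight knot exterior in Gompf's infinite order corks \cite{Go}.
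\end{remark}

Our method says nothing about the value of $b_2$ between ours and that of Mu\~noz.

\begin{question}
Is there a simply connected K-contact $5$-manifold with $b_2=1$ which admits no Sasakian structure?
\end{question}

\section{A torus bundle domain and a periodic open book}

In this section we construct a Liouville filling $W_0$ of $(\Sigma,\xi_{can})$ with Euler characteristic $1$. We write $t_\ell$ for the right-handed Dehn twist along a curve $\ell$, and $t_\partial$ for the boundary twist of a once-punctured torus.

Let $\varphi=\frac{1+\sqrt5}{2}$ and $c=\log\varphi$. Embed $\Lambda=\Z[\varphi]$ as a lattice in $\R^2$ by $\nu\mapsto(\nu,\nu')$, where $\nu'$ is the Galois conjugate. Multiplication by $\varphi^2$ is the map $A(q_1,q_2)=(\varphi^2q_1,\varphi^{-2}q_2)$. Consider the torus bundle
$$
Q=(\R\times \R^2/\Lambda)\,/\,(t,q)\sim(t-2c,Aq).
$$
The forms $\alpha_1=e^t\,dq_1$ and $\alpha_2=e^{-t}\,dq_2$ are well defined on $Q$. On $V=[-1,1]_z\times Q$, put
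$$
\lambda=\alpha_2+z\alpha_1,\qquad \omega=d\lambda=-dt\wedge\alpha_2+dz\wedge\alpha_1+z\,dt\wedge\alpha_1 .
$$
The form $\omega$ is symplectic, and its Liouville field is $-\partial_t+2z\partial_z$. So $V$ is a Liouville domain, with two convex boundary components $Q_\pm=\{\pm1\}\times Q$. The map
$$
J(z,t,q_1,q_2)=(-z,\;t-c,\;-\varphi q_1,\;\varphi^{-1}q_2)
$$
acts on $\Lambda$ as multiplication by $-\varphi$. It preserves $\lambda$ and interchanges $Q_-$ and $Q_+$.

Let $\gamma=\{q=0\}\subset Q$. The form $\lambda$ vanishes on the cylinder $[-1,1]\times\gamma$, so the cylinder is Lagrangian and tangent to the Liouville field. Note that $J$ preserves the orientation of $\gamma$. Let $\ell\subset Q_-$ be the closed straight line through $0$ in the fiber $t=0$, in the direction $1=(1,1)\in\Lambda$. Then $\gamma$ and $\ell$ are Legendrian, and they meet in one point. Let $F\subset Q_-$ be a ribbon of $\gamma\cup\ell$, that is, a thin surface tangent to the contact planes along $\gamma\cup\ell$ on which $\beta:=\lambda|_F$ is a Liouville form. It is a once-punctured torus.

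\begin{lemma}\label{page}
$F$ is a page of an open book of $Q_-$ with monodromy $t_\partial t_\ell$.
\end{lemma}

\begin{proof}
Write the points of a fiber as $y\cdot 1+\theta\cdot(-\varphi)$, with $y,\theta\in\R/\Z$. The contact form of $Q_-$ becomes
$$
\alpha_2-\alpha_1=(e^{-t}-e^t)\,dy+(\varphi^{-1}e^{-t}+\varphi e^t)\,d\theta .
$$
Let $x$ be the ratio of the first coefficient to the second. As $t$ decreases from $0$ to $-2c$, $x$ increases from $0$ to $1$. Computing $A^{-1}$ in this basis gives
$$
Q_-=[0,1]\times T^2\,/\,(1,y,\theta)\sim(0,2y+\theta,y+\theta),
$$
with contact structure $\ker(d\theta+x\,dy)$. Here $\gamma=\{y=\theta=0\}$ and $\ell=\{x=\theta=0\}$.

The gluing map is $(y,\theta)\mapsto(y,y+\theta)$ followed by the shear $(y,\theta)\mapsto(y+\theta,\theta)$. If the shear is omitted, we get the circle bundle $Q_0$ of Euler number $-1$ over the $(x,y)$-torus, with connection form $d\theta+x\,dy$. It has a standard open book with monodromy $t_\partial$. The binding is one fiber, and the pages are the rotations of a section over the rest of the base. The graph $\gamma\cup\ell\subset Q_0$ projects to a spine of the punctured base, and its ribbon is transverse to the fibers. So we may take this ribbon to be a page. The curve $\ell_1=\{x=0,\theta=\frac12\}$ is the copy of $\ell$ on the opposite page, and its page framing agrees with its framing by the torus $\{x=0\}$.

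To recover $Q_-$, cut $Q_0$ along $\{x=0\}$ and glue $(0^-,y,\theta)$ to $(0^+,y+\theta,\theta)$. Deform this gluing, keeping it fixed on $\ell$, to $(y+\chi(\theta),\theta)$, where $\chi$ rises from $0$ to $1$ near $\theta=\frac12$ and is locally constant elsewhere. The deformation carries the ribbon along, and it turns the regluing into a Dehn surgery on $\ell_1$.

To find the coefficient, orient $\ell_1$ by $y$. The manifold is oriented by $d\theta\wedge dx\wedge dy$, so the meridian $\mu$ runs in the direction of increasing $\theta$ on the side $x<0$. The new meridian disk is $\{y=0\}$ on the side $x<0$, and $\{y=\chi(\theta)\}$ on the side $x>0$. Its boundary is $\mu-\ell_1$. Thus the coefficient is $-1$ relative to the page, and the surgery composes the monodromy with $t_\ell$.
\end{proof}

Let $\psi$ be a Dehn twist of $F$ about a curve parallel to $\gamma$. For now it may have either handedness. We support it in a thin annulus next to $\gamma$, on the side into which $\ell$ departs. Choose the twisting profile so that $\psi$ is area preserving and has zero flux. Then $\psi^*\beta-\beta=dh$ with $h$ supported in the annulus, and $h$ is as small as we like if the annulus is thin enough. With $\phi^u$ denoting the Reeb flow of $Q_-$, define
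$$
i_-:F\hookrightarrow Q_-,\qquad i_+(p)=J\big(\phi^{-h(p)}(\psi(p))\big)\in Q_+ ,
$$
where $i_-$ is the inclusion. Both embeddings pull $\lambda$ back to $\beta$, and both send $\gamma$ to $\gamma$.

Two disjoint Liouville embeddings of $(F,\beta)$ in a convex boundary can be joined by a symplectic handle \cite{Av}. The handle is $[-1,1]_\sigma\times\mathcal N$, where $\mathcal N$ is $F\times[-\epsilon,\epsilon]_u$ with its corners rounded, and it carries the Liouville form $\beta-\sigma\,du-2u\,d\sigma$. Its ends $\{\pm1\}\times\mathcal N$ are attached to standard neighborhoods of $i_\pm(F)$. Let $W_0$ be the Liouville domain obtained from $V$ in this way. Its Euler characteristic is $0-\chi(F)=1$.

\begin{lemma}\label{boundary}
The contact boundary of $W_0$ is $(\Sigma,\xi_{can})$.
\end{lemma}

\begin{proof}
By Lemma \ref{page}, $i_-(F)$ and $i_+(F)$ are pages of open books of $Q_-$ and $Q_+$. As mapping classes of $F$, the monodromies are $t_\partial t_\ell$ and $t_\partial t_{\ell'}$, where $\ell'=\psi^{-1}(\ell)$. The boundary of $W_0$ is obtained by gluing together the complements of neighborhoods of these pages. Hence it has an open book with monodromy $t_\partial^2t_\ell t_{\ell'}$. The curves $\ell$ and $\ell'$ meet once, so $t_\partial=(t_\ell t_{\ell'})^6$, and the monodromy is $(t_\ell t_{\ell'})^{13}$. This is the open book of $\Sigma$ as the $13$-fold cyclic cover of $\s^3$ branched over the right-handed trefoil.

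The surface $\{0\}\times\partial\mathcal N$ is a union of two pages, and it is convex with the binding as its dividing set. The contact structure is fillable, hence tight on both sides of this surface. By Torisu's uniqueness theorem \cite{To} (see also \cite{Et}), it is the one supported by the open book.

The monodromy is periodic, and the binding is the Seifert fiber of order $13$ with its fiber orientation. By \cite[Theorem 4.1]{Ch}, the supported contact structure is $\s^1$-invariant with empty dividing set. By \cite[Lemma 2.2]{Ch} there is only one such structure up to contactomorphism, and it is $\xi_{can}$.
\end{proof}

As a check, the last two paragraphs of the proof can be replaced by the theorem of Mark and Tosun \cite{MT} that all tight contact structures on $\Sigma$ are contactomorphic.

\section{Luttinger surgery and the fundamental group}

The cylinder $[-1,1]\times\gamma\subset V$ and the cylinder $[-1,1]\times\gamma\times\{0\}$ in the handle are both Lagrangian and tangent to the Liouville field. They fit together to form a Lagrangian torus $T$ in the interior of $W_0$.

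We recall Luttinger surgery \cite{Lu,ADK}. Let $\mu$ be a meridian of a Lagrangian torus, and let $s$ be the Lagrangian push-off of a simple essential curve on the torus. For either sign, one can remove a small neighborhood of the torus and glue it back so that $\mu\pm s$ bounds a disk. The symplectic form extends over the result. The operation changes neither the boundary nor the Euler characteristic.

To apply this to $T$, we need to know its Lagrangian framing. Describe normal vectors to $\gamma\subset Q$ by their components $(\alpha_1,\alpha_2)$.

\begin{lemma}\label{framing}
The Lagrangian framing of $T$ is given by a normal field $n$ which equals $(-z,1)$ over $V$, and which is tangent to $F$ and transverse to $\gamma$ over the handle.
\end{lemma}

\begin{proof}
The vector $(1,1)$ lies in the contact plane of $Q_-$, and $J$ sends it to $(-1,1)$. So the two descriptions fit together. Over $V$ we have $\omega(\partial_t,n)=-1-z^2\neq0$. Over the handle, $\omega$ pairs $n$ nontrivially with the tangent vector of $\gamma$, because $d\beta$ is an area form. Now identify the normal bundle of $T$ with $T^*T$. Then $n$ is a $1$-form which is nowhere zero on the circles parallel to $\gamma$, so it is homotopic through nowhere zero forms to a closed one.
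\end{proof}

Next we fix generators for the fundamental group of $Q\setminus\gamma$. Replace $\gamma$ by its circle bundle of normal directions, and call the resulting manifold $E$. Let $\Phi\subset E$ be the fiber $t=0$, a torus with one boundary circle. The base point is the direction $(0,1)$ on this circle, which is fixed by $A$. Paths are composed from left to right. Let $\kappa$ be the counterclockwise boundary loop of $\Phi$. Let $\tau$ be the loop which follows $\gamma$ with constant direction $(0,1)$, oriented so that $\tau g\tau^{-1}=A_*(g)$ for $g\in\pi_1(\Phi)$. The loops $\kappa$ and $\tau$ commute.

For a primitive vector $\nu\in\Lambda$ with argument $\vartheta\in\R$, define a loop $[\nu,\vartheta]$ in $\Phi$ as follows. Turn along the boundary from the angle $\frac\pi2$ to the angle $\vartheta$, follow the straight segment $\nu$, and then turn from the angle $\vartheta+\pi$ to $\frac\pi2$. Directly from the definition,
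\begin{equation}\label{reverse}
[-\nu,\vartheta+\pi]=[\nu,\vartheta]^{-1}\kappa^{-1}.
\end{equation}
If $|\vartheta|<\frac\pi2$ we write simply $[\nu]$. This loop is represented by the segment from $(0,\epsilon)$ to $(0,\epsilon)+\nu$, and $A_*[\nu]=[\varphi^2\nu]$.

Suppose that two such vectors $\nu_1,\nu_2$ form a basis of $\Lambda$, and that $\nu_1$ has the smaller slope. The triangle with vertices $0,\nu_1,\nu_1+\nu_2$, shifted by $(0,\epsilon)$, contains no lattice point. Hence $[\nu_1+\nu_2]=[\nu_1][\nu_2]$. The shifted parallelogram spanned by $\nu_1,\nu_2$ contains only the lattice point $\nu_2$. Hence $\kappa=[\nu_2]^{-1}[\nu_1][\nu_2][\nu_1]^{-1}$.

Put $a=[1]$ and $b=[\varphi]$. Since $\varphi^2=\varphi+1$ and $\varphi^3=\varphi+\varphi^2$, we obtain
\begin{equation}\label{groupE}
\pi_1(E)=\langle a,b,\tau\mid \tau a\tau^{-1}=ba,\ \tau b\tau^{-1}=b^2a\rangle,\qquad \kappa=a^{-1}bab^{-1}.
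\end{equation}

\begin{lemma}\label{presentation}
For a suitable handedness of $\psi$, there is a Luttinger surgery $W$ of $W_0$ along $T$ such that $\pi_1(W)$ is a quotient of $\pi_1(E)$ in which $\tau=ab\kappa$.
\end{lemma}

\begin{proof}
The complement of $T$ in $W_0$ is the union of two pieces. The first is $[-1,1]\times E$, which we project to $E$. The second is the product of an interval with $\mathcal N\setminus\gamma$. The space $\mathcal N\setminus\gamma$ is homotopy equivalent to the torus around $\gamma$, together with the arc obtained by cutting $\ell$ at $\gamma$. So $\pi_1(W_0\setminus T)$ is generated by $\pi_1(E)$ and one more loop $s$ through the handle. The loop $s$ commutes with $\kappa$ and $\tau$, and the arc contributes one further relation.

We choose $s$ as follows. It starts at $(z,t)=(-1,0)$, and runs through the handle over the point $\gamma\cap\ell$ to $(z,t)=(1,-c)$. It then returns along the cylinder in $V$, with $t\in[-c,0]$. Throughout, it is pushed off $T$ in the direction $n$. It is joined to the base point by turning from $\frac\pi4$ to $\frac\pi2$. By Lemma \ref{framing}, $s$ is a Lagrangian push-off. The loop $\kappa$ is a meridian of $T$.

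The arc leaves $\gamma$ in the direction $n$ and returns from the direction $-n$. As $z$ goes from $-1$ to $1$, the angle of $n$ goes from $\frac\pi4$ to $\frac{3\pi}4$, and that of $-n$ goes from $\frac{5\pi}4$ to $\frac{7\pi}4$. At $z=-1$ the arc is the segment $1$, and it gives the loop $a$. At $z=1$ it is the image of $\psi(\ell)$ under $J$. This runs once along $\gamma$, in the direction $n$ from it, and then follows the segment $-\varphi$. The argument of $-\varphi$ must be taken in $(\frac\pi2,\pi)$. By \eqref{reverse}, the arc therefore gives the loop $\tau^{\pm1}b^{-1}\kappa^{-1}$, where the sign depends on the handedness of $\psi$. Choose the sign $+$. The further relation is then
$$
a\,s=s\,\tau b^{-1}\kappa^{-1}.
$$
Let $W$ be the Luttinger surgery which kills $\kappa s$. In $\pi_1(W)$ we have $s=\kappa^{-1}$, so $a=\tau\kappa^{-1}b^{-1}$, as claimed.
\end{proof}

\begin{lemma}\label{trivial}
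The quotient of \eqref{groupE} by the relation $\tau=ab\kappa$ is trivial.
\end{lemma}

\begin{proof}
Set $P=ab^{-1}$ and $R=ba^{-1}b^{-1}$. Then $b=(PR)^{-1}$, $a=Pb$ and $\kappa=PRP^{-1}R^{-1}$. With $K=RP^2R$, the three relations read
$$
\tau P\tau^{-1}=PR,\qquad \tau R\tau^{-1}=RPR,\qquad \tau=PK^{-1}.
$$
The first gives $PK=KRP$. The first two give $\tau RP^{-1}\tau^{-1}=R$, that is, $K^{-1}RP^{-1}K=P^{-1}RP$. Since $K^{-1}R=R^{-1}P^{-2}$, this says
$$
K=P^3RP^{-1}RP .
$$
Substituting this in the left side of $PK=KRP$, we find $K=P^4RP^{-1}$. Compare the three expressions for $K$, and write $U=RP$. The result is
\begin{equation}\label{two}
UPUP=P^4U,\qquad U^{-1}PU=P^{-2}UP^2 .
\end{equation}
The fourth power of the second relation is $U^{-1}P^4U=P^{-2}U^4P^2$. By the first relation, the left side equals $PUP$. Hence $P^3U=U^4P$. The first relation now becomes $UPUP=PU^4P$, so $UP=PU^3$. Therefore
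$$
P^3U=U^4P=PU^{12},
$$
and $P^2=U^{11}$. In particular $P^2$ commutes with $U$, and the second relation in \eqref{two} gives $P=U$. The first then gives $U=1$. So $P$, $R$ and $\tau$ are trivial.
\end{proof}

\noindent{\bf Proof of Proposition \ref{filling}:}

\vspace{2mm}

By Lemma \ref{boundary}, $W$ is a strong filling of $(\Sigma,\xi_{can})$. It is simply connected by Lemmas \ref{presentation} and \ref{trivial}. Since its boundary is connected, duality shows that $H_3(W)=0$ and that $H_2(W)$ is free. As $\chi(W)=\chi(W_0)=1$, we have $H_2(W)=0$. Thus $W$ is contractible. \qed

\section{K-contact $5$-manifolds via contact gluing}

We begin with the topology of circle actions. Suppose $\s^1$ acts effectively and without fixed points on a closed oriented $5$-manifold $M$, as the Reeb flow of a contact form. The quotient $X$ is a symplectic orbifold. Its underlying space is a manifold except at finitely many {\bf singular points}, whose links are lens spaces. Apart from isolated orbits, the nontrivial stabilizers occur over closed surfaces $D_i\subset X$, the {\bf isotropy surfaces}. The order $m_i$ of the generic stabilizer over $D_i$ is called its {\bf multiplicity}.

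Locally, the isotropy surfaces are images of the coordinate axes under a faithful diagonal action of a cyclic group on $\C^2$. So at most two of them pass through any point, and two which meet have coprime multiplicities. Koll\'ar \cite{K1,K2} (see also \cite{Mu}) proved that if $H_1(M,\Z)=0$, then
\begin{equation}\label{kollar}
H_2(M,\Z)=\Z^{\,b_2(X)-1}\oplus\bigoplus_i(\Z/m_i)^{2g(D_i)} .
\end{equation}

Give $z_1,z_2,z_3,w$ the weights $39,26,6,1$. Let
$$
\mathcal A=\{z_1^2+z_2^3+z_3^{13}=0\}\subset\C^4,
$$
and let $\mathcal A^*$ be its smooth locus, which is the complement of the $w$-axis. Then $\bar X=(\mathcal A\setminus0)/\C^*$, and $o$ is the image of the $w$-axis. The action of $\C^*$ on $\mathcal A^*$ is free except on three orbits in $\{w=0\}$. These give singular points of orders $2$, $3$ and $13$. The curve $C_\infty=\{w=0\}$ is a sphere through all three, and its complement is contractible. So $b_2(\bar X)=1$. If $H$ denotes the class of $C_\infty$, then
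\begin{equation}\label{numbers}
H^2=\frac{78}{39\cdot26\cdot6}=\frac1{78},\qquad K_{\bar X}=(78-39-26-6-1)H=6H .
\end{equation}

\begin{proposition}\label{construction}
Let $f_0,\dots,f_r$ be weighted homogeneous polynomials of positive degrees $d_0,\dots,d_r$, none of which vanishes at $(0,0,0,1)$. Suppose that they cut out smooth connected divisors in $\mathcal A^*$ with normal crossings, and let $D_i\subset\bar X$ be the corresponding curves. Let $p_0,\dots,p_r$ be distinct primes with $p_i\nmid 78d_i$. Then there is a simply connected closed $5$-manifold $M$ with a K-contact form such that:
\begin{itemize}
\item[(1)] the Reeb flow is a circle action, whose quotient $X$ is obtained from $\bar X$ by replacing a neighborhood of $o$ with $W$;
\item[(2)] the isotropy surfaces are the $D_i$, with multiplicities $p_i$;
\item[(3)] $H_2(M,\Z)=\bigoplus_i(\Z/p_i)^{2g(D_i)}$.
\end{itemize}
\end{proposition}

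\begin{proof}
Let $\bar M$ be the intersection of the unit sphere in $\C^{r+5}$ with the three-dimensional complete intersection
$$
z_1^2+z_2^3+z_3^{13}=0,\qquad v_i^{p_i}=f_i(z_1,z_2,z_3,w),\quad 0\leq i\leq r .
$$
By Hamm's theorem \cite{Ha}, the link of an $n$-dimensional complete intersection is $(n-2)$-connected, whether or not the singularity is isolated. So $\bar M$ is simply connected.

Put $\Pi=\prod p_i$. Let $\s^1$ act with weights $39\Pi,26\Pi,6\Pi,\Pi$ on $z_1,z_2,z_3,w$, and with weight $d_i\Pi/p_i$ on $v_i$. Since $p_i\nmid d_i$, the subgroup of order $\Pi$ acts as the product of the groups of $p_i$-th roots of unity on the $v_i$. Hence the action is effective, the quotient is $\bar X$, and the isotropy surfaces are the $D_i$ with multiplicities $p_i$. The preimage $O$ of $o$ is a single free orbit. By the assumption on the divisors, $\bar M\setminus O$ is smooth.

Divide the standard contact form of the sphere by its value on the generator of the action. This gives the usual weighted Sasakian form $\eta$. Its restriction to $\bar M\setminus O$ is a contact form whose Reeb flow is the action.

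We now modify $\bar M$ near $O$. The action on the sphere is free near $O$, so the quotient of the sphere is a K\"ahler manifold near $o$. It contains the germ $(\bar X,o)$, which is isomorphic to the singularity $z_1^2+z_2^3+z_3^{13}=0$. Choose a real analytic K\"ahler potential $\varrho$ with a nondegenerate minimum at $o$, and let $\lambda_o$ be the associated primitive of the K\"ahler form. Over a small ball, trivialize the circle bundle so that $\eta=d\theta+\lambda_o$. A small sublevel set $B\subset\bar X$ of $\varrho$ is a cone, disjoint from the $D_i$. Its boundary is convex, and is $(\Sigma,\xi_{can})$ by \cite{CNP}. The part of $\bar M$ over $B$ is $B\times\s^1$.

Since $H^2(W,\partial W;\R)=0$, the symplectic form of $W$ has a primitive $\lambda_W$ which extends the Liouville form given near the boundary. Rescale $\lambda_W$, and enlarge $W$ by a piece of the symplectization. We may then assume that $\lambda_W$ and $\lambda_o$ agree along $\partial W=\partial B$, and hence on collars. Define
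$$
M=\big(\bar M\setminus \operatorname{int}(B)\times\s^1\big)\cup\big(W\times\s^1\big),
$$
and extend $\eta$ over the second piece by $d\theta+\lambda_W$. This is a contact form whose Reeb flow is a circle action, so it is K-contact. Statements (1) and (2) hold by construction.

Both $B$ and $W$ are contractible. By van Kampen's theorem $\pi_1(M)=\pi_1(\bar M)=1$, and by the Mayer--Vietoris sequence $b_2(X)=b_2(\bar X)=1$. Now (3) follows from \eqref{kollar}.
\end{proof}

\section{The canonical class of a Sasakian quotient}

A closed Sasakian manifold always carries a Sasakian structure whose Reeb flow is a circle action \cite{Ru}. In dimension $5$, the quotient of such an action is a normal projective surface with cyclic quotient singularities, and the isotropy surfaces are algebraic curves \cite[Chapter 7]{BG}. The next lemma collects what we need about these surfaces. Most of it is in \cite{K1}.

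\begin{lemma}\label{quotient}
Let $S$ be such a quotient of a simply connected Sasakian rational homology $5$-sphere. Let $n_j$ be the orders of its singular points, and let $N=\prod n_j$.
\begin{itemize}
\item[(1)] The multiplicities of the isotropy curves are pairwise coprime.
\item[(2)] The $n_j$ are pairwise coprime, and there are at most four of them.
\item[(3)] $H_2(S,\Z)=\Z H$ for an ample class $H$ with $H^2=1/N$. If a curve of class $dH$ misses the $j$-th singular point, then $n_j\mid d$.
\item[(4)] Write $K_S=kH$. If an isotropy curve $D$ has class $dH$ and genus $g$, then
$$
\frac{d(d+k)}{N}=2g-2+\sum_j\Big(1-\frac1{n_j}\Big),
$$
where the sum is over the singular points on $D$.
\item[(5)] $K_S$ is not homologous to an effective divisor.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{kollar}, $b_2(S)=1$. So any two curves meet, which gives (1).

Let $S_0$ be the complement of small cone neighborhoods of the singular points. Its preimage in the $5$-manifold is the complement of neighborhoods of finitely many circles, hence simply connected. The fibers are connected, so $S_0$ is simply connected. Thus $H^2(S_0)\cong H_2(S)$ is infinite cyclic, and the cohomology sequence of $(S_0,\partial S_0)$ becomes
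$$
0\to H_2(S_0)\to H_2(S)\to\bigoplus_j\Z/n_j\to0 .
$$
It follows that the $n_j$ are pairwise coprime, and that $H_2(S_0)$ is generated by $NH$, where $H$ generates $H_2(S)$. The pairing between $H_2(S_0)$ and $H_2(S)$ is unimodular, so $H^2=1/N$. A curve which misses the $j$-th point maps to zero in $\Z/n_j$. This proves (3).

For a normal projective surface with quotient singularities and the rational homology of $\C\P^2$, the orbifold Bogomolov--Miyaoka--Yau inequality gives $\sum_j(1-1/n_j)\leq3$; see \cite{K3}, and \cite{KM} for the case where $-K_S$ is ample. Five pairwise coprime integers greater than $1$ violate this inequality, which completes (2).

Part (4) is the adjunction formula, since $D$ is locally the image of a coordinate axis.

For (5), suppose that $K_S$ is homologous to an effective divisor $D$. Let $\tilde S$ be the minimal resolution, and let $\tilde D$ be the proper transform. Then $K_{\tilde S}-\tilde D$ is homologous to an integral combination of exceptional curves. As $b_1(\tilde S)=0$, the two are linearly equivalent. So there is a nonzero holomorphic $2$-form on the smooth locus of $S$. It extends over $\tilde S$, because the singularities are quotient singularities. Hence $b^+(\tilde S)=2p_g+1\geq3$. But $b^+(\tilde S)=b^+(S)=1$.
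\end{proof}

By (3) and (4), an isotropy curve which misses all the singular points has class $xNH$ for a positive integer $x$, and its genus satisfies
\begin{equation}\label{cartier}
2g-2=Nx^2+kx .
\end{equation}
We now show that enough values of this polynomial determine $N$ and $k$. Write
$$
G(m)=2g_m-2=78m^2+6m .
$$

\begin{lemma}\label{arithmetic}
Let $N\geq1$ and $k$ be integers. Suppose that for all but at most eight $m\in\{1,\dots,180\}$, there is a positive integer $x_m$ with $G(m)=Nx_m^2+kx_m$. Then $N=78$ and $k=6$.
\end{lemma}

\begin{proof}
Call $m$ good if $x_m$ exists. For good $m$ we have $Nx_m+k=G(m)/x_m>0$, and therefore $x_m$ increases strictly with $m$. There are two good values $m<m'\leq10$, and
$$
N\leq N(x_{m'}-x_m)=\frac{G(m')}{x_{m'}}-\frac{G(m)}{x_m}<\frac{G(m')}{x_{m'}} .
$$
So $Nx_{m'}<G(10)=7860$. Since $k=G(m')/x_{m'}-Nx_{m'}$, we conclude that $N<7860$ and $|k|<7860$.

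For real $m>0$ consider
$$
h(m)=\sqrt{k^2+4NG(m)}=\sqrt{312N\Big(m+\frac1{26}\Big)^2+\Delta},\qquad \Delta=k^2-\frac{6N}{13}.
$$
If $m$ is good, then $h(m)=2Nx_m+k$ is an integer. We have $h''=312N\Delta/h^3$. Also $h\geq\sqrt{312N}\,m$ and $|\Delta|<7860^2$. For $m\geq154$ it follows that
$$
|h''(m)|<\frac{7860^2}{17\cdot154^3}<1 .
$$
Divide $154,\dots,180$ into nine triples of consecutive integers. One of the triples, say $m,m+1,m+2$, consists of good values. The second difference $h(m)-2h(m+1)+h(m+2)$ is an integer, and it equals $h''$ at some point of $[m,m+2]$. So it vanishes, and hence $\Delta=0$.

Thus $13k^2=6N$, which means that $k=6e$ and $N=78e^2$ for some integer $e$. Then $Nx^2+kx=G(ex)$. The polynomial $G$ is injective on $\Z$, so $ex_m=m$ and $ex_{m+1}=m+1$. This forces $e=1$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}:}

\vspace{2mm}

We first construct the K-contact structure. Take $f_0=z_3-w^6$, of degree $6$. It cuts out a smooth divisor in $\mathcal A^*$. The curve $D_0$ is the affine curve $z_1^2+z_2^3+1=0$ with one point added, so it has genus $1=g_0$. For $1\leq m\leq r$, let $f_m$ be a generic polynomial of degree $78m$. The monomials $z_1^{2m},z_2^{3m},z_3^{13m},w^{78m}$ have no common zero on $\bar X$. By Bertini's theorem, the $D_m$ with $m\geq1$ are smooth connected curves which avoid all singular points of $\bar X$, and the whole collection has normal crossings. By \eqref{numbers},
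$$
2g(D_m)-2=78mH\cdot(78mH+6H)=G(m),
$$
so $g(D_m)=g_m$. The primes are greater than $r$, so they divide neither $78$ nor any of the degrees. Proposition \ref{construction} now gives a K-contact structure on $M$.

Suppose next that $M$ is Sasakian, and let $S$ be a quotient as in Lemma \ref{quotient}. By \eqref{kollar} and Lemma \ref{quotient}(1), for each $m$ exactly one isotropy curve of positive genus has multiplicity divisible by $p_m$, and this curve $C_m$ has genus $g_m$. The $g_m$ are distinct, so the $C_m$ are distinct. There are at most four singular points, and each lies on at most two isotropy curves. So \eqref{cartier} holds for all but at most eight of the $C_m$. By Lemma \ref{arithmetic},
$$
N=78,\qquad K_S=6H .
$$

Let $dH$ be the class of the genus one curve $C_0$. Lemma \ref{quotient}(4) gives
$$
d(d+6)=\sum_j\Big(78-\frac{78}{n_j}\Big),
$$
where the $n_j$ in the sum are pairwise coprime divisors of $78$. For $n_j=2,3,6,13,26,39,78$ the summand is $39,52,65,72,75,76,77$, respectively. Sums with two terms equal $91,111,115,124,127$ or $137$, and the only sum with three terms is $163$. The values of $d(d+6)$ for $d\geq1$ are
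$$
7,\ 16,\ 27,\ 40,\ 55,\ 72,\ 91,\ 112,\ 135,\ 160,\ 187,\ \dots
$$
Hence $d=6$ or $d=7$. If $d=7$, then $C_0$ passes through points of orders $2$ and $3$, and it misses a point of order $13$. Lemma \ref{quotient}(3) would give $13\mid7$. So $d=6$, and $C_0$ is homologous to $K_S$. This contradicts Lemma \ref{quotient}(5). \qed

\vspace{3mm}

\noindent{\bf Proof of Theorem \ref{sphere}:}

\vspace{2mm}

Apply Proposition \ref{construction} to the single polynomial $f_0=w$, with $p_0=5$. The isotropy surface is the sphere $C_\infty$. So $M$ is simply connected with $H_2(M,\Z)=0$, and it is diffeomorphic to $\s^5$ by \cite{Sm}.

Suppose that the circle action is conjugate to the Reeb flow of a Sasakian structure, with quotient $S$. Then $S$ is homeomorphic to $X$. It has three singular points, of orders $2$, $3$ and $13$, and its isotropy curve $D$ has genus $0$ and passes through all three. By \eqref{numbers} we have $|D^2|=1/78$. In the notation of Lemma \ref{quotient}, this means that $N=78$ and $d=1$. The adjunction formula reads
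$$
\frac{1+k}{78}=-2+\frac12+\frac23+\frac{12}{13}=\frac7{78}.
$$
So $K_S$ is homologous to $6D$, contradicting Lemma \ref{quotient}(5). \qed

\end{document}
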